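# DOUBLE AFFINE HECKE ALGEBRAS FOR ARBITRARY REDUCTIVE GROUPS OVER 2-DIMENSIONAL LOCAL FIELDS

Claude

*Autonomous unpublished manuscript*

A 2-dimensional local field is a complete discretely valued field $K$ whose residue field $k$ is a non-archimedean local field. Either $K\simeq k((t))$, or $K$ has mixed characteristic, like the fraction field of the $p$-adic completion of $\mathbb Z_p((u))$.

Over $k$, the Iwahori–Hecke algebra of every connected reductive group is an extended affine Hecke algebra, and non-split groups give unequal parameters. Over $K$, the analogous statement is known for split groups in equal characteristic. Kapranov [Kap1, Theorem 3.3.8] attached to a split, simple, simply connected group over $k((t))$ a regularized algebra of double cosets. He identified it with a version of Cherednik's double affine Hecke algebra [Ch] with equal parameters. Gaitsgory and Kazhdan [GK] then showed that it is the full endomorphism algebra of the universal unramified principal series.

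We prove both theorems for **every connected reductive group over every 2-dimensional local field**, with no condition on ramification or characteristic (Theorems 3.2.2 and 3.2.3). The Hecke algebra is an extended Cherednik algebra with two parameters $q_s,q'_s$ at each node, which are read off from the valencies of a tree. Every affine Cartan matrix occurs, and so does the non-reduced type $(C_n^\vee,C_n)$. The statement about endomorphisms holds at every level, and over every ring in which the residual characteristic is invertible. We do not consider deeper congruence subgroups.

Two tools of the split theory are missing here. In mixed characteristic the Schubert varieties are not varieties over $k$. Also, if $k$ is imperfect, the group need not become quasi-split over an unramified extension, and the usual reduction to rank one reductive groups over $k$ is not available. We use only the valued root datum and the topology of bounded subgroups. From these we show that each panel of the building is compact and is the boundary of a locally finite tree. The tree is supplied by a theorem of Caprace, Cornulier, Monod and Tessera [CCMT].

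Section 1 constructs the homogeneous spaces. Section 2 constructs the trees and defines the algebra. The results are stated in Section 3 and proved in Section 4. The Appendix collects the facts about topological groups that we use.

The definition of the regularized algebra is Kapranov's. He also predicted, at the end of [Kap2], that his theorem for split groups would hold in mixed characteristic once the flag space was given an ind-profinite structure; we do this in (1.5). The filtration by Schubert cells is used as in [GK]. The formula for the generators in terms of intertwining operators is modelled on the $p$-adic theory [Cas], [Lu]. Different convolution algebras, supported on the Tits cone, are attached to Kac–Moody groups over $k$ in [BKP] and, with unequal parameters, in [BGR]. For another convolution algebra, attached to $GL_n(K)$, see [Ma].

## §1. Reductive groups and their flag spaces.

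**(1.1) Fields.** Let $\mathcal O\subset K$ be the discrete valuation ring and $\mathfrak m$ its maximal ideal. Let $\mathbb F_q$, of characteristic $p$, be the residue field of $k=\mathcal O/\mathfrak m$. The rank 2 valuation of $K$ is denoted $\operatorname{val}$. It is Henselian.

By Cohen's structure theorem, $\mathcal O$ is either $k[[t]]$ or a finite free algebra over $\varprojlim(\mathbb Z/p^n)((u))$. Fix such a presentation. Each $\mathcal O/\mathfrak m^n$ becomes a second countable, totally disconnected, locally compact ring, and $\mathcal O$ receives the projective limit topology. We use this topology unless the valuation topology is mentioned.

A bounded subset of a finite-dimensional $K$-space lies in an $\mathcal O$-lattice, and inherits a topology independent of that lattice. Polynomial maps are continuous on bounded sets. Fix $\varpi\in\mathcal O^*$ with $\varpi^n\to0$, for instance a uniformizer of $k$, respectively $u$. The word *lattice* alone means a free abelian group of finite rank.

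**(1.2) Parahoric subgroups.** Let $G\subset SL(V)$ be a connected reductive $K$-group. Let $S$ be a maximal split torus, $Z$ its centralizer, and $N$ the group of $K$-points of its normalizer. For a non-divisible root $a$, let $U_a$ be the root group and $G_a$ the Levi subgroup generated by $Z$ and $U_{\pm a}$. Writing $X^*$ for $K$-rational characters, set
$$Z_b=\{z\in Z(K):\chi(z)\in\mathcal O^*\ \ \forall\chi\in X^*(Z)\},$$
$$Z^0=\{z\in Z(K):\operatorname{val}\chi(z)=0\ \ \forall\chi\in X^*(Z)\}.$$
Let a bar denote the residue in $k$. The functions $\operatorname{ord}_k\bar\chi$ identify $Z_b/Z^0$ with a lattice in $X_*(S)_{\mathbb Q}$. The classes of the elements $\mu(\varpi)$, $\mu\in X_*(S)$, form a subgroup of finite index.

**(1.2.1) Theorem.** *The root datum of $G(K)$ has a valuation compatible with the discrete valuation of $K$. A subset of $G(K)$ is bounded if and only if it has bounded orbits in the resulting extended building.*

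We quote this result. For groups that are quasi-split over the maximal unramified extension it is in [BT2], and for classical groups in [BT1, §10]. Exceptional groups are treated in [MSV], [St], and boundedness in [Ro]. The general statement is assembled in [Zi, §1].

(The delicate rank one indices ${}^2E_{6,1}^{29}$, $E_{7,1}^{48}$, $E_{8,1}^{91}$ do not occur over $K$. They require an anisotropic quadratic form of dimension $>8$, or of dimension 8 with non-trivial discriminant. But an anisotropic form over $K$ has four anisotropic residue forms over $\mathbb F_q$, whose dimensions add up to its own. So its dimension is at most 8. In case of equality all four are norm forms, and the discriminant is trivial.)

Fix an alcove $C$ in the apartment of $S$, and let $I$ be its pointwise stabilizer. A half-apartment $\gamma$ of direction $a$ determines a subgroup $U_\gamma\subset U_a(K)$. We use the following standard consequences of (1.2.1); see [BT1, §§6, 7].

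**(B1)** The group $W^e=N/Z_b$ is $\widehat W\rtimes\Omega$, where $\widehat W$ is an affine Weyl group and $\Omega$ is the stabilizer of $C$. We have $G(K)=\coprod_{w\in W^e}IwI$, and $I$ belongs to a Tits system with Weyl group $\widehat W$. For a set $J$ of simple reflections generating a finite group $W_J$, put $P_J=IW_JI$.

**(B2)** The group $I$ is open in the valuation topology. The group $I\cap wIw^{-1}$ is generated by $Z_b$ and the $U_\gamma$ with $\gamma\supset C\cup wC$. The group $I\cap G_a(K)$ is generated by $Z_b$ and the $U_\gamma\subset I$ of direction $\pm a$.

**(B3)** Let $s$ be a simple reflection. Let $\gamma_s$, of direction $a_s$, be the half-apartment containing $C$ but not $sC$. Consider the panel $F_s=P_s/I$, with its points $\infty=I$ and $0=sI$. The $U_\gamma$ with $\gamma\supset C$, $\gamma\ne\gamma_s$, act trivially on $F_s$. The permutation groups $U_s,U_s^-$ induced by $U_{\gamma_s},U_{-\gamma_s}$ fix $\infty$, respectively $0$, and are simply transitive on the other points. If $u\in U_{\gamma_s}$ acts non-trivially, there are unique $u',u''\in U_{-\gamma_s}$ such that
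$$m(u)=u'uu''\in N,$$
and $m(u)$ represents $s$.

**(1.2.2) Lemma.** *(a) Each $P_J$ is a closed subgroup of $SL(L)$ for some $\mathcal O$-lattice $L$, hence a Polish group. Its quotients by deep congruence subgroups are locally compact and locally pro-$p$.*

*(b) If $\gamma$ has direction $a$ and $\langle a,\mu\rangle>0$, then conjugation by $\mu(\varpi)$ contracts $U_\gamma$ to $1$, uniformly on compact sets.*

*(c) The groups $Z^0$ and $U_\gamma$ are Polish, and each of their compact subsets lies in a compact subgroup. They have no non-zero homomorphisms to a lattice.*

*Proof:* (a) Let $x$ lie in a minimal facet. Its stabilizer $G_x$ is a maximal bounded subgroup, so it equals $G(K)\cap SL(L)$ for some $L$ and is closed. The pointwise stabilizer of any facet is an intersection of such groups. In particular $I$ is closed. The group $P_J$ is a finite union of double cosets of $I$, hence analytic, and it has finite index in the pointwise stabilizer of a facet. It is closed by (A.1b).

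Let $\mathcal G$ be the schematic closure of $G$ in $SL(L)$, and $G_{x,n}$ the kernel of $G_x=\mathcal G(\mathcal O)\to\mathcal G(\mathcal O/\mathfrak m^n)$. By Greenberg's theorem [Gr], for $n'\gg n$ the groups $\mathcal G(\mathcal O/\mathfrak m^{n'})$ and $\mathcal G(\mathcal O)$ have the same image modulo $\mathfrak m^n$. We obtain a surjection $\mathcal G(\mathcal O/\mathfrak m^{n'})\to G_x/G_{x,n}$ with closed graph. It is continuous and open by (A.1a), and its source is locally compact and locally pro-$p$. Finally, if $P_J$ fixes $x$, it contains $G_{x,n}$ for large $n$, by (B2).

(b) In a basis of weight vectors, this conjugation multiplies the non-zero entries of $u-1$ by positive powers of $\varpi$.

(c) Both groups are closed in conjugates of $I$. By (A.2) and (A.1c), it suffices to show that all eigenvalues of their elements have $\operatorname{val}=0$. This is clear for $U_\gamma$.

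For $z\in Z^0$ we use an argument in the spirit of [Pr]. Decompose each $K$-representation of $Z$ according to the valuations of the eigenvalues of $z$. This grading is defined over $K$, because $\operatorname{val}$ is Henselian. It is compatible with morphisms and tensor products. Composing with any rational linear form on the value group gives a fractional $K$-cocharacter of $Z$, which necessarily lies in $X_*(S)_{\mathbb Q}$. It pairs trivially with $X^*(Z)$, so it is zero. ∎

Give $U_s$ and $U_s^-$ the quotient topologies. Let $z_s=\mu(\varpi)$, where $\mu\in X_*(S)$ is a positive multiple of $a_s^\vee$.

**(1.2.3) Lemma.** *The orbit maps $U_s\to F_s\setminus\{\infty\}$ and $U_s^-\to F_s\setminus\{0\}$ are homeomorphisms. The set $F_s\setminus\{0,\infty\}$ is the union of the $\langle z_s\rangle$-translates of a compact set. The space $F_s$ is compact and totally disconnected.*

*Proof:* By (1.2.2a), $F_s$ is locally compact and totally disconnected. The first assertion is (A.1a). By (1.2.2b) and (A.1d), $z_s$ contracts compact subsets of $F_s\setminus\{\infty\}$ to $0$, and $z_s^{-1}$ contracts compact subsets of $F_s\setminus\{0\}$ to $\infty$.

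Let $B\not\ni\infty$ be a compact open neighborhood of $0$, and put $D=B\setminus z_sB$. Every $\langle z_s\rangle$-orbit other than $0,\infty$ meets the compact set $D$. The sets $z_s^nD$ tend to $0$ as $n\to+\infty$ and to $\infty$ as $n\to-\infty$. Compactness follows. ∎

**(1.3) Central extensions.** Let $1\to A\to\Gamma\to G(K)\to1$ be a central extension by a lattice $A$, possibly zero. A tilde denotes the preimage of a subgroup in $\Gamma$.

**(1.3.1) Definition.** *The extension is admissible if it splits over $I$ and its class in each $H^2(P_J,A)$ has finite order.*

**(1.3.2) Example.** Push out the Steinberg extension of $SL_\infty(K)$ along the composite $K_2(K)\to k^*\to\mathbb Z$ of the tame symbol and $\operatorname{ord}_k$. The result splits over $SL_\infty(\mathcal O)$, and hence, by conjugation, over every bounded subgroup of $SL_n(K)$. So its pullback along any representation $G\to SL_n$ is admissible.

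If $G$ is split, simple and simply connected, the same symbol defines Matsumoto's extension. It splits over $G(\mathcal O)$, and a non-zero multiple of it is such a pullback [Mat], [BD]. It is therefore admissible. For $K=k((t))$ it is the quotient by $\mathcal O_k^*$ of the group used in [Kap1].

From now on $\Gamma$ is admissible. For some $d$ there is a homomorphism $h_J:\widetilde P_J\to\frac1dA$ extending the inclusion of $A$. It embeds $\widetilde P_J$ in $P_J\times\frac1dA$ with finite index. The image of $\widetilde I\simeq I\times A$ is closed by (A.1c). So the image of $\widetilde P_J$ is analytic, hence open. Thus $\widetilde P_J$ is a Polish group covering $P_J$. By (A.1a,c), these topologies are independent of choices, and are compatible with inclusions and conjugations.

The groups $Z^0$ and $U_\gamma$ lie in conjugates of $I$, so they lift to $\Gamma$. The lifts are unique by (1.2.2c). We regard these groups, and the elements $m(u)$, as lying in $\Gamma$. In particular $Z^0$ is normal in $\widetilde N$.

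**(1.4) The subgroup $\Delta$.** Let $\Delta$ be the intersection of the kernels of all homomorphisms $\widetilde I\to\mathbb Z$. Put
$$\Lambda=\widetilde I/\Delta,\qquad \widetilde W=\widetilde N/Z^0,\qquad \Xi=\Gamma/\Delta,\qquad \widehat F=\Gamma/\widetilde I.$$
By (B2) and (B3), the image of $I$ among the permutations of $F_s$ normalizes $U_s$. Let $\delta_s(i)$ be the factor by which conjugation by $i\in I$ multiplies volumes in $U_s$. It is a power of $p$, since $U_s$ is locally pro-$p$. By (1.2.2b), $\delta_s(\mu(\varpi))\neq1$ whenever $\langle a_s,\mu\rangle\ne0$.

**(1.4.1) Proposition.** *(a) The group $\Delta$ is open in $\widetilde I$. It is generated by $Z^0$ and the $U_\gamma$ with $\gamma\supset C$. The group $\Lambda=\widetilde Z_b/Z^0\simeq A\oplus Z_b/Z^0$ is a lattice.*

*(b) The $\Delta$-orbits on $\Xi$ are the distinct sets $\Sigma_x=\Delta x\Delta/\Delta$, $x\in\widetilde W$. Each $\Sigma_x$ maps bijectively onto the cell $\widetilde Ix\widetilde I/\widetilde I$.*

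*Proof:* (a) The listed groups lie in $\Delta$. They generate a normal subgroup of $\widetilde I$ whose product with $\widetilde Z_b$ is $\widetilde I$. Consider the following homomorphisms on $\widetilde I$: the projection to $A$ given by a splitting, the $\operatorname{ord}_k\bar\chi$ for $\chi$ in a basis of $X^*(G)$, and the $\log_p\delta_s$. They are continuous. Since the $a_s$ and $X^*(G)$ span $X^*(S)_{\mathbb Q}$, their common kernel on $\widetilde Z_b$ is $Z^0$. This proves (a).

(b) By (B2), $\widetilde I\cap x\widetilde Ix^{-1}=\widetilde Z_b\,(\Delta\cap x\Delta x^{-1})$. Hence $\Delta\cap x\widetilde Ix^{-1}=\Delta\cap x\Delta x^{-1}$. Now apply (B1). ∎

So $\Delta$ generalizes the subgroup $\Delta_1$ of [Kap1]. The group $\widetilde W$ is an extension of $W^e$ by $\Lambda$. We write $\Lambda$ additively, and denote by $[\lambda]\in\widetilde W$ the element given by $\lambda\in\Lambda$. The preimage $\widetilde\Omega\subset\widetilde W$ of $\Omega$ normalizes $\Delta$, so it acts on $\Xi$ from the right.

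**(1.5) The topology of the flag space.** By (1.2.3) and (A.1d), the map $\widetilde P_s\to F_s$ has a continuous section. Let $C_s$ be its compact image.

For a sequence in $\Gamma$, write $g_m\to g$ if $(g_m)$ is a termwise product of finitely many sequences, each constant or convergent in $\widetilde I$ or in some $\widetilde P_s$, and $g$ is the product of their limits. This relation is compatible with products and inverses.

**(1.5.1) Lemma.** *If $g_m\to g$ and all $g_m$ lie in $\widetilde I$, then $g\in\widetilde I$ and $g_m$ converges to $g$ in $\widetilde I$.*

*Proof:* We may pass to subsequences. Write the constant factors as products of elements of the $\widetilde P_s$ and of $\widetilde I\widetilde\Omega$. Move the latter to the right by conjugation. Their product has trivial image in $\Omega$. So $g_m=p_{1,m}\cdots p_{n,m}i_m$, with factors converging in $\widetilde P_{s_1},\dots,\widetilde P_{s_n},\widetilde I$. We use induction on $n$.

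Suppose that the word $s_1\cdots s_n$ is reduced and $n>0$. For each $m$, some $p_{j,m}$ lies in $\widetilde I$. Along a subsequence $j$ is fixed, and this factor can be absorbed into the next one.

Otherwise, by Tits's solution of the word problem, braid moves produce two equal adjacent letters, whose factors can be merged. It remains to realize a braid move between $s$ and $r$. Rewrite the relevant subproduct using
$$\widetilde P_s\widetilde P_r\cdots=\widetilde P_{\{s,r\}}=\widetilde P_r\widetilde P_s\cdots,$$
taking all new factors except the last in $C_r$ or $C_s$. Along a subsequence these factors converge. The last one then converges in $\widetilde P_{\{s,r\}}$, hence in the closed subgroup to which it belongs. The product of the limits is unchanged. ∎

The letter $Y$ will denote a finite subset of $W^e$ that is closed downwards in the Bruhat order. Put $\Gamma_Y=\widetilde IY\widetilde I$, $\Xi_Y=\Gamma_Y/\Delta$ and $\widehat F_Y=\Gamma_Y/\widetilde I$. Call a subset of either quotient *closed* if its preimage in $\Gamma$ contains the limits of its convergent sequences.

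For each $w\in W^e$ fix a reduced expression $w=s_1\cdots s_n\omega$ with $\omega\in\Omega$. Fix also lifts $\dot\omega\in\widetilde N$, with $\dot1=1$.

**(1.5.2) Proposition.** *The space $\widehat F_Y$ is compact, metrizable and totally disconnected, and $\Xi_Y\to\widehat F_Y$ is a trivial $\Lambda$-covering. Inclusions of the sets $Y$ give closed embeddings, and $\widetilde I$ acts continuously. Multiplication identifies the cell of $w$ homeomorphically with $\prod_j(C_{s_j}\setminus\widetilde I)$.*

*Proof:* Let $C_Y=\coprod_{w\in Y}C_{s_1}\times\dots\times C_{s_n}$, and define $\pi:C_Y\to\Gamma_Y$ by $\pi(c)=c_1\cdots c_n\dot\omega$. Then $\Gamma_Y=\pi(C_Y)\widetilde I$.

Suppose that $\pi(c_m)i_m\to g$. Along a subsequence $c_m\to c$, and (1.5.1) shows that $i_m\to\pi(c)^{-1}g$ in $\widetilde I$. So $\Gamma_Y$ is closed, and $\widehat F_Y$, $\Xi_Y$ carry the quotient topologies from $C_Y$, $C_Y\times\Lambda$.

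By (1.5.1) again, the relation $E=\{(c,c'):\pi(c)^{-1}\pi(c')\in\widetilde I\}$ is closed, and the resulting map $E\to\Lambda$ is locally constant. Hence $\widehat F_Y$ is compact Hausdorff, and so metrizable.

If $w$ is maximal in $Y$, its cell is open. Its preimage $\prod(C_{s_j}\setminus\widetilde I)$ maps onto it bijectively, hence homeomorphically. Points of this cell thus have bases of compact open neighborhoods. Total disconnectedness follows by induction on $Y$.

Let $\xi\in\Xi_Y$ lie over $y\in\widehat F_Y$. On the fiber of $C_Y$ over $y$, the equation $\pi(c)[\phi(c)]\Delta=\xi$ defines a locally constant function $\phi$ with values in $\Lambda$. Extend it to a locally constant function on $C_Y$. The pairs $(c,c')\in E$ with $\pi(c)[\phi(c)]\Delta\neq\pi(c')[\phi(c')]\Delta$ form a compact set, whose image in $\widehat F_Y$ misses $y$. So $\Xi_Y$ is trivial near $y$. It is trivial globally because the base is profinite.

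Finally, every convergent sequence in $\Xi_Y$ has a subsequence which lifts to a convergent sequence in $C_Y\times\Lambda$. This gives the continuity of the action. ∎

In the setting of [Kap1], the maps from $C_Y$ are continuous for the topologies defined there by $k$-points. So those topologies agree with ours.

## §2. Trees and Cherednik algebras.

**(2.1) The tree of a simple reflection.** Fix $s$, and write $U=U_s$, $U^-=U_s^-$, $\gamma=\gamma_s$, $a=a_s$.

**(2.1.1) Proposition.** *The group $U$ has an increasing filtration by compact open subgroups $U(j)$, $j\in\mathbb Z$, with union $U$ and trivial intersection, having the following properties. We write $j(u)=j$ if the image of $u\in U_\gamma$ lies in $U(j)\setminus U(j-1)$.*

*(a) There are powers $q_s\ge q'_s>1$ of $p$ such that $[U(j):U(j-1)]$ is $q_s$ for even $j$ and $q'_s$ for odd $j$.*

*(b) There are $\alpha_s^\vee\in\Lambda$ and an involution $\dot s\in\widetilde W$ such that $m(u)=[j(u)\alpha_s^\vee]\,\dot s$ in $\widetilde W$. As $j(u)\to\infty$, the image of $u'$ in $U^-$ tends to $1$.*

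*(c) There is a linear form $\alpha_s:\Lambda\to\mathbb Z$ with $\alpha_s(\alpha_s^\vee)=2$ such that*
$$s\lambda=\lambda-\alpha_s(\lambda)\alpha_s^\vee,\qquad [\lambda]U(j)[\lambda]^{-1}=U(j+\alpha_s(\lambda)).$$
*In particular, $q_s=q'_s$ unless $\alpha_s(\Lambda)=2\mathbb Z$.*

*(d) There is a subgroup $\mathcal K\subset\widetilde P_s$ containing a representative of $\dot s$, the preimage of $U(0)$ in $U_\gamma$, and all $u'$ with $j(u)\geq0$, such that $\mathcal K\Delta/\Delta$ is the image of a continuous section of $\widetilde P_s/\Delta\to F_s$.*

*Proof: Step 1. A hyperbolic group.* Let $M$ be the permutation group of $F_s$ induced by $P_s$. With the quotient topology it is totally disconnected and locally compact, by (1.2.2a). The stabilizer $\bar Z$ of the two points $0,\infty$ is the image of $Z_b$. The stabilizer of $\infty$ is $U\rtimes\bar Z$, also topologically, by (A.1a). Let $\bar N$ be the stabilizer of the set $\{0,\infty\}$.

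The image $z$ of $z_s$ is central in $\bar Z$ and is inverted by $\bar N\setminus\bar Z$. It generates a discrete subgroup, since $\delta_s(z)\ne1$. The elements $\mu(\varpi)$ with $\langle a,\mu\rangle=0$ act trivially on $F_s$. So the image of $Z^0$ in $\bar N/\langle z\rangle$ is an open normal subgroup of finite index. By (1.2.2c) and (A.1d), it is locally elliptic in the sense of (A.2). Hence so is $\bar N/\langle z\rangle$.

In $M$, the elements $u',u''$ are determined by
$$u'^{-1}\infty=u0,\qquad u''\infty=u^{-1}0.\tag{2.1.2}$$
So $m:U\setminus\{1\}\to\bar N$ is continuous. Since $m(zuz^{-1})=z^2m(u)$, Lemma 1.2.3 shows that its image is compact modulo $\langle z\rangle$. There is therefore an open subgroup $\bar N'\subset\bar N$ which contains $z$ and all $m(u)$, and is compact modulo $\langle z\rangle$.

Put $M'=U\bar N'U$. Conjugating the equation $u=u'^{-1}m(u)u''^{-1}$ by an element of $\bar N'\setminus\bar Z$ shows that $U^-\subset M'$. Hence $M'$ is stable under left multiplication by $\bar N'$ and by $U$, so it is a subgroup. It is $\sigma$-compact and doubly transitive on $F_s$. Since $M=M'\bar Z$, it has countable index, so it is open.

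The subgroup $U\rtimes\langle z\rangle$ is closed and cocompact in $M'$. A $z$-invariant probability measure on $F_s$ is supported on $\{0,\infty\}$, so none is $M'$-invariant. Thus $M'$ is not amenable. By (A.3), $M'$ acts continuously and properly on a locally finite tree with all valencies at least 3, and the action on the ends is doubly transitive.

*Step 2. The filtration.* By properness, $z$ translates an axis. For $u\in U$ we have $z^nuz^{-n}\to1$, so $u$ fixes a ray towards the repelling end of $z$. Similarly, each element of $U^-$ fixes a ray towards the attracting end. The group $\bar Z\cap\bar N'$ commutes with $z$ and so fixes both ends. The stabilizer of $\infty$ in $M'$ is a maximal subgroup. So $F_s$ is equivariantly identified with the set of ends, $\infty$ being the repelling end and $0$ the attracting one.

Number the vertices $o_j$ of the axis so that $o_j\to\infty$ as $j\to+\infty$. Let $U(j)$ be the stabilizer of $o_j$ in $U$. As $U$ is simply transitive on the ends other than $\infty$, the intersection of the $U(j)$ is trivial, and $U(j)$ is transitive on the neighbors of $o_j$ other than $o_{j+1}$. So $o_j$ has valency $1+[U(j):U(j-1)]$. The index is a power of $p$, since $z$ contracts $U(j)$ into a pro-$p$ group.

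If $j(u)=j$, then (2.1.2) shows that $u'$ and $u''$ fix exactly those $o_i$ with $i\le j$. This gives the last assertion of (b). It also shows that $m(u)$ acts on the axis as the reflection in $o_j$. So the valencies have period 2, and (a) holds after a shift of the numbering.

*Step 3. The lattice.* Consider the homomorphism $h$ on $\widetilde P_s\cap\widetilde{G_a(K)}$ whose components are $h_{\{s\}}$ and the $\operatorname{ord}_k\bar\chi$, for $\chi$ in a basis of $X^*(G_a)$. It kills $Z^0$ and $U_{\pm\gamma}$, hence all $m(u)$. By (B2), its restriction to $\widetilde I\cap\widetilde{G_a(K)}$ factors through $\Lambda$.

The kernel $\Lambda_s$ of $h$ on $\Lambda$ is $s$-stable, has rank one, and maps injectively to $\mathbb Qa^\vee$. So $s=-1$ on $\Lambda_s$, and $\delta_s$ is injective there. All products $m(u)m(u_1)$ lie in $\Lambda_s$. The element $m(u)^2$ is also fixed by $s$, so it is trivial.

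The product $m(u)m(u_1)$ translates the axis by $2(j(u)-j(u_1))$. Hence
$$\delta_s(m(u)m(u_1))=(q_sq'_s)^{j(u)-j(u_1)}.$$
Injectivity of $\delta_s$ now gives (b), with $0\neq\alpha_s^\vee\in\Lambda_s$. If $y\in\widetilde Z_b$ has class $\lambda$, then $m(yuy^{-1})=[\lambda-s\lambda]m(u)$. Together with (b), this gives (c).

*Step 4. The section.* Let $\mathcal K$ be generated by the elements of $U_\gamma\cup U_{-\gamma}$ that fix $o_0$. It contains the required elements. An element of $\mathcal K\cap\widetilde I$ is killed by $h$ and normalizes $U(0)$, so it lies in $\Delta$. Thus $\mathcal K\Delta/\Delta\to F_s$ is injective.

Let $U^-(0)$ be the stabilizer of $o_0$ in $U^-$. The compact subset $U(0)\dot s\Delta/\Delta\cup U^-(0)\Delta/\Delta$ of this orbit maps onto $F_s$, by (2.1.2). This proves (d). ∎

**(2.2) The root datum.** The form $\alpha_s$ vanishes on $A$. Modulo $A$, the elements $\alpha_s$ and $\alpha_s^\vee$ are negative multiples of $a_s$ and $a_s^\vee$. So $(\alpha_s(\alpha_r^\vee))$ is a direct sum of affine Cartan matrices, with Weyl group $\widehat W$.

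Suppose that $x\in\widetilde W$ takes $\gamma_s$ to $\gamma_r$. Conjugation by $x$ identifies $U_s$ with $U_r$, compatibly with $m$. By (2.1.1b), there is an integer $n$ such that
$$x\alpha_s^\vee=\alpha_r^\vee,\qquad x\dot sx^{-1}=[n\alpha_r^\vee]\,\dot r,\qquad xU_s(j)x^{-1}=U_r(j+n).\tag{2.2.1}$$
Consequently $(q_s,q'_s)=(q_r,q'_r)$, and $n$ is even if $q_s\neq q'_s$.

**(2.3) The algebra.** Denote the basis elements of the group algebra of $\widetilde\Omega\supset\Lambda$ by $e^\omega$. Let $\mathbb C(\Lambda)$ be the fraction field of $\mathbb C[\Lambda]$. Put
$$X_s=(q_sq'_s)^{1/2}e^{\alpha_s^\vee},\qquad b_s=\frac{(q_s-1)+q_s(q'_s-1)e^{\alpha_s^\vee}}{1-X_s^2},$$
$$c_s=q_s-b_s=\frac{(1-(q_sq'_s)^{1/2}X_s)(1+(q_s/q'_s)^{1/2}X_s)}{1-X_s^2}.$$
Define an automorphism of $\mathbb C(\Lambda)$ by ${}^s(e^\lambda)=e^\lambda X_s^{-\alpha_s(\lambda)}$. It is an involution, and
$${}^sX_s=X_s^{-1},\qquad b_s+{}^sb_s=q_s-1.\tag{2.3.1}$$
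If $q_s=q'_s$, then $b_s=(q_s-1)/(1-X_s)$. So $X_s^n$ and $(1-X_s^n)b_s$ lie in $\mathbb Z[1/p][\Lambda]$ whenever $n$ is even or $q_s=q'_s$.

**(2.3.2) Definition.** *The Cherednik algebra $\mathcal H$ of $\Gamma$ is the $\mathbb Z[1/p]$-algebra generated by $\mathbb Z[1/p][\widetilde\Omega]$ and elements $T_s$, subject to the following relations:*

1. *$(T_s-q_s)(T_s+1)=0$.*
2. *The $T_s$ satisfy the braid relations of $\widehat W$.*
3. *If $\omega\in\widetilde\Omega$ and $\omega\dot s\omega^{-1}=[n\alpha_r^\vee]\dot r$, then $e^\omega T_s(e^\omega)^{-1}=X_r^nT_r+(1-X_r^n)b_r$.*

For $\omega\in\Lambda$, the last relation is the Bernstein–Lusztig relation
$$T_s\theta-{}^s\theta\,T_s=b_s(\theta-{}^s\theta),\qquad\theta\in\mathbb Z[1/p][\Lambda].$$
After $T_s$ is replaced by $q_s^{-1/2}T_s$, these are the relations of the double affine Hecke algebra in [Mac, §4.7], with parameters $\tau_s=q_s^{1/2}$ and $\tau'_s=(q'_s)^{1/2}$.

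If $\widehat W$ is irreducible, there is a primitive relation $\sum n_s\alpha_s^\vee\in A$ with all $n_s>0$. The central monomial $\prod X_s^{n_s}$ plays the role of Cherednik's difference parameter.

For $w=s_1\cdots s_n\omega$ as in (1.5), put
$$T_w=T_{s_1}\cdots T_{s_n}e^{\dot\omega},\qquad \dot w=\dot s_1\cdots\dot s_n\dot\omega.$$
The relations show that the $T_w$ span $\mathcal H$ as a left $\mathbb Z[1/p][\Lambda]$-module.

## §3. Hecke operators. The main theorems.

**(3.1) Function spaces.** Let $\mathcal F_0$ be the space of functions $\Xi\to\mathbb C$ whose restriction to each $\Xi_Y$ is locally constant with compact support. Give it the projective limit topology, the spaces of restrictions being discrete. This is equivalent to regarding it as a strict pro-vector space, as in [Kap1].

The group $\Gamma$ acts by left translations, and $\widetilde\Omega$ acts by $(e^\omega f)(g)=f(g\omega)$. Put $\mathcal F^{\rm rat}=\mathbb C(\Lambda)\otimes_{\mathbb C[\Lambda]}\mathcal F_0$. It contains $\mathcal F_0$.

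More generally, let $R$ be a commutative ring and $\zeta:A\to R^*$ a character, called the *level*. Let $\mathcal F_{0,\zeta}$ consist of the functions $f:\Xi\to R$ with $f(\xi a)=\zeta(a)f(\xi)$ whose restriction to each $\Xi_Y$ is locally constant, with support compact modulo $A$. The tautological character with values in $R=\mathbb C[A]$ gives back $\mathcal F_0$.

**(3.2) The theorems.** Let $K$ be any 2-dimensional local field, $G$ any connected reductive $K$-group, and $\Gamma$ any admissible central extension of $G(K)$.

**(3.2.1) Theorem.** *Each $\Sigma_x$, $x\in\widetilde W$, has a positive $\Delta$-invariant Radon measure, unique up to a scalar. For $f\in\mathcal F_0$ the integral*
$$(\tau_xf)(g)=\int_{\Sigma_x}f(g\xi)\,d\xi$$
*converges absolutely. There is a non-zero $\theta\in\mathbb C[\Lambda]$ such that $\theta\tau_x$ preserves $\mathcal F_0$.*

The regularized Hecke operator is $\tau_x^{\rm rat}f=\theta^{-1}\otimes\theta\tau_xf$. It is semilinear with respect to an automorphism of $\mathbb C[\Lambda]$, so it extends to $\mathcal F^{\rm rat}$. Following Kapranov, put
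$$H_{\rm rat}=\sum_{x\in\widetilde W}\mathbb C(\Lambda)\,\tau_x^{\rm rat},\qquad H(\Gamma,\Delta)=\{\phi\in H_{\rm rat}:\phi(\mathcal F_0)\subset\mathcal F_0\}.$$
Write $\tau_s=\tau_{\dot s}$. We normalize the measure on $\Sigma_{\dot s}\simeq U_s$ so that $U_s(-1)$ has volume 1.

**(3.2.2) Theorem.** *The space $H_{\rm rat}$ is an algebra. The assignments $e^\omega\mapsto e^\omega$ and $T_s\mapsto\tau_s^{\rm rat}+b_s$ define an isomorphism*
$$\mathcal H\otimes\mathbb C\ \xrightarrow{\ \sim\ }\ H(\Gamma,\Delta).$$

**(3.2.3) Theorem.** *Suppose that $p$ is invertible in $R$. For every level $\zeta$, the same operators give an isomorphism*
$$\mathcal H\otimes_{\mathbb Z[1/p][A],\,\zeta}R\ \xrightarrow{\ \sim\ }\ \operatorname{End}_\Gamma(\mathcal F_{0,\zeta})$$
*onto the algebra of all continuous $R$-linear $\Gamma$-endomorphisms. The $T_w$, $w\in W^e$, form a basis over $R\otimes_{\mathbb Z[A]}\mathbb Z[\Lambda]$.*

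**(3.3) Examples.** Suppose that $G$ is quasi-split over the maximal unramified extension of $K$. By [BT2], $F_s$ is then the flag variety of a reductive $k$-group of semisimple $k$-rank one, and $U_s$ is its root group. By (2.1.1b), our filtration is the Bruhat–Tits filtration. So $q_s+1$ and $q'_s+1$ are the valencies of the Bruhat–Tits tree of that group, listed in [Ti]. For other groups the parameters are determined by (2.1.1), but we have not tabulated them.

(a) Let $G$ be split, simple and simply connected, with Matsumoto's extension. Then $\Lambda=\mathbb Z\oplus X_*(S)$, $\Omega=1$ and $q_s=q'_s=q$. For $K=k((t))$ we recover the theorems of [Kap1] and [GK]. In mixed characteristic we obtain the same algebra.

(b) For a twisted loop group over $k((t))$ with $k=\mathbb Q_p(\mu_3)$, the rank one groups are split, so again $q_s=q'_s=q$. The Cartan matrix is the twisted affine one. Together with (a), this gives every affine Cartan matrix.

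(c) Let $E/K$ be the quadratic extension obtained by enlarging $\mathbb F_q$, and let $\varpi_1,\varpi_2$ be local parameters of $K$. Choose four numbers $d_{ij}\in\{0,1\}$, with $i,j\in\{0,1\}$. Let $G$ be the unitary group for $E/K$ of the sum of $n\geq1$ hyperbolic planes and the anisotropic form $\langle\varpi_1^i\varpi_2^j:d_{ij}=1\rangle$.

Then $\widehat W$ has type $\widetilde C_n$ and $\Lambda/A=\mathbb Z^n$. The interior nodes have $q_s=q'_s=q^2$. The end nodes, indexed by $j=0,1$, correspond to the unitary groups over $k$ of a hyperbolic plane plus $\langle\varpi_1^i:d_{ij}=1\rangle$. At these nodes
$$\alpha_s(\Lambda)=2\mathbb Z,\qquad\{q_s,q'_s\}=\{q^{1+2d_{0j}},\,q^{1+2d_{1j}}\}.$$
We get Sahi's algebra of type $(C_n^\vee,C_n)$ [Sa]. Its four end parameters can be chosen independently in $\{q,q^3\}$. They are indexed by the four classes of $\operatorname{val}(K^*)$ modulo 2.

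(d) Let $G=GL_n(D)$, where $D$ is any central division algebra over $K$, possibly wildly ramified. Its residue division ring $\bar D$ is locally compact, with a finite residue field of some order $Q$. Here $F_s=\mathbb P^1(\bar D)$. We get type $A_{n-1}^{(1)}$, with $\Omega=\mathbb Z$ and all parameters equal to $Q$.

## §4. Rank one operators and the proofs.

**(4.1) The operators $T_s$.** For a function $f$ on $\Xi$, define its Mellin transform by
$$\hat f(g)=\sum_{\lambda\in\Lambda}f(g[\lambda])e^{-\lambda}.$$
Then $\hat f(g[\lambda])=e^\lambda\hat f(g)$. By (1.5.2), $f$ lies in $\mathcal F_0$ if and only if $\hat f$ takes values in Laurent polynomials and $g_m\to g$ implies $\hat f(g_m)=\hat f(g)$ for large $m$.

Fix $s$ and drop it from the notation where convenient. Since $\delta_s(\Delta)=1$, Haar measure on $U\simeq\Sigma_{\dot s}$ is $\Delta$-invariant. Let $v_j$ be the volume of $U(j)\setminus U(j-1)$. Then $v_0=q_s-1$, $v_1=q_s(q'_s-1)$ and $v_{j+2}=q_sq'_sv_j$. Hence
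$${}^s(v_je^{j\alpha^\vee})=v_{-j}e^{-j\alpha^\vee},\qquad b=-\sum_{j>0}v_{-j}e^{-j\alpha^\vee},\tag{4.1.1}$$
where $b$ is expanded in negative powers of $X$.

From $u=u'^{-1}m(u)u''^{-1}$ and (2.1.1b) we get
$$u\dot s\Delta=u'^{-1}[j(u)\alpha^\vee]\Delta.\tag{4.1.2}$$
Given $f\in\mathcal F_0$ and $g\in\Gamma$, choose an even $n\ge0$ such that $\hat f(gu'^{-1})=\hat f(g)$ whenever $j(u)>n$. For these $u$ we have $\hat f(gu\dot s)=e^{j(u)\alpha^\vee}\hat f(g)$. In particular, the integrand of $(\tau_sf)(g)=\int_Uf(gu\dot s)\,du$ has compact support.

If $\omega\in\widetilde\Omega$ and $\omega\dot s\omega^{-1}=[l\alpha_r^\vee]\dot r$, a change of variables using (2.2.1) gives
$$e^\omega\tau_s(e^\omega)^{-1}=\tau_rX_r^{-l}.\tag{4.1.3}$$
Taking $\omega\in\Lambda$, we find $\tau_s\theta={}^s\theta\,\tau_s$ for $\theta\in\mathbb C[\Lambda]$. It follows that, coefficientwise,
$$\widehat{\tau_sf}(g)={}^s\Bigl(\int_U\hat f(gu\dot s)\,du\Bigr).$$

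Define
$$(T_sf)(g)=\int_Uf(gu\dot s)\,du-\sum_{j>0}v_{-j}\,f(g[-j\alpha^\vee]).\tag{4.1.4}$$
Splitting the integral at $U(n)$ and using (4.1.1), we obtain
$$\widehat{T_sf}(g)={}^s\Bigl(\int_{U(n)}\hat f(gu\dot s)\,du\Bigr)-\sum_{j=1}^nv_{-j}e^{-j\alpha^\vee}\hat f(g)+X^{-n}b\,\bigl(\hat f(g)-{}^s\hat f(g)\bigr).\tag{4.1.5}$$

**(4.1.6) Proposition.** *The operator $T_s$ is a continuous $\Gamma$-endomorphism of $\mathcal F_0$. It preserves the functions with values in $\mathbb Z[1/p]$.*

*Proof:* By (2.3), the right side of (4.1.5) is a Laurent polynomial. It has coefficients in $\mathbb Z[1/p]$ if $f$ does. It depends only on the function $y\mapsto\hat f(gy)$ on $\widetilde P_s$.

Let $g_m\to g$. We claim that this function is the same for $g_m$ and for $g$ when $m$ is large. Otherwise, along a subsequence, there are $y_m\in C_s$ converging to some $y$, with $\hat f(g_my_m)\neq\hat f(gy_m)$. This is impossible, since both arguments converge to $gy$. Hence $T_sf\in\mathcal F_0$.

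The restriction of $T_sf$ to $\Xi_Y$ depends only on the restriction of $f$ to $\Xi_{Y\cup Ys}$. So $T_s$ is continuous. ∎

Thus $\tau_s^{\rm rat}=T_s-b_s$ is defined and is semilinear. Suppose now that $p\in R^*$. By (1.5.2), the space of restrictions of $\mathcal F_{0,\zeta}$ to $\Xi_Y$ is
$$C_c^\infty(\Xi_Y,\mathbb Z[1/p])\otimes_{\mathbb Z[1/p][A]}R.$$
Here we use that locally constant functions extend from closed subsets of profinite sets. So the $T_s$, and their products $T_w$, act on $\mathcal F_{0,\zeta}$ by base change.

**(4.2) Triangularity.** Adjust the section $C_s$ by a locally constant $\widetilde Z_b$-valued factor, so as to obtain a continuous map $\iota:U_s\to\widetilde P_s$ with $\iota(u)\Delta=u\dot s\Delta$. By (1.5.2), the map
$$(u_1,\dots,u_n)\mapsto\iota(u_1)\cdots\iota(u_n)\dot\omega\Delta$$
identifies $\prod U_{s_j}$ with $\Sigma_{\dot w}$, and $\Sigma_{\dot w}$ is an open sheet of $\Xi$ over the cell of $w$.

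The integral of a non-negative function $f$ against the product measure is the iterated integral $(\tau_{s_1}\cdots\tau_{s_n}e^{\dot\omega}f)(1)$. This measure is $\Delta$-invariant, because the operators are equivariant. We use it to define $\tau_{\dot w}$, and we put $\tau_{[\lambda]\dot w}=e^\lambda\tau_{\dot w}$.

The group $\Delta$ acts transitively on $\Sigma_x$ through a locally compact, locally pro-$p$ quotient. So the invariant measure is unique up to a scalar.

Moreover, *every $\Delta$-invariant linear functional $C_c^\infty(\Sigma_x,R)\to R$ is a multiple of the integral*. Indeed, fix $\xi\in\Sigma_x$. If $J'$ is an open normal subgroup of an open pro-$p$ subgroup $J$, then $J\xi$ is a disjoint union of a $p$-power number of translates of $J'\xi$. Therefore the coinvariants of $C_c^\infty(\Sigma_x,\mathbb Z[1/p])$ form a cyclic module. Integration maps this module onto $\mathbb Z[1/p]$, hence isomorphically.

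**(4.2.1) Lemma.** *The value $(T_wf)(1)$ depends only on the restriction of $f$ to $\Xi_{\le w}$. If $f$ vanishes on $\Xi_{<w}$, this value equals $(\tau_{\dot w}f)(1)$.*

*Proof:* We use induction on the length of the reduced expression. The first assertion is clear. Write $w=s_1w'$ and apply (4.1.4) to $T_{w'}f$, where $T_{w'}$ is the product of the remaining factors. The sum vanishes, because $w'<w$. In the integral, the translate $f(u\dot s_1\,\cdot)$ vanishes on $\Xi_{<w'}$, because $\widetilde P_{s_1}\Xi_{<w'}\subset\Xi_{<w}$. So the induction hypothesis applies. ∎

**(4.2.2) Proposition.** *The $T_w$ form a basis of $\operatorname{End}_\Gamma(\mathcal F_{0,\zeta})$ over $R\otimes_{\mathbb Z[A]}\mathbb Z[\Lambda]$. If $(\phi f)(1)$ depends only on $f|_{\Xi_Y}$, then the expansion of $\phi$ involves only $w\in Y$.*

*Proof:* Every continuous $\phi$ admits such a $Y$. If $Y$ is empty, then $\phi=0$ by equivariance. Otherwise let $w$ be maximal in $Y$, and write $\Lambda=A\oplus\Lambda_0$.

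Let $f$ run over the functions vanishing on $\Xi_{Y\setminus\{w\}}$. Then $f|_{\Xi_Y}$ runs over $\bigoplus_{\lambda\in\Lambda_0}C_c^\infty(\Sigma_{[\lambda]\dot w},R)$. Since $f\mapsto(\phi f)(1)$ is $\Delta$-invariant, there are $r_\lambda\in R$ such that, for these $f$,
$$(\phi f)(1)=\sum_{\lambda\in\Lambda_0}r_\lambda\,(e^\lambda\tau_{\dot w}f)(1).$$

Choose such a function $f_w$ whose restriction to $\Xi_Y$ is supported on $\Sigma_{\dot w}A$ and has integral 1 over $\Sigma_{\dot w}$. Equivariance gives $(\phi f_w)([-\lambda])=r_\lambda$. Since $\phi f_w\in\mathcal F_{0,\zeta}$, only finitely many $r_\lambda$ are non-zero.

By (4.2.1), the endomorphism $\phi-\sum r_\lambda e^\lambda T_w$ admits the smaller set $Y\setminus\{w\}$. Induction shows that the $T_y$, $y\in Y$, span $\phi$. If $\phi=\sum_{y\in Y}\theta_yT_y$, the same test function recovers the coefficients of $\theta_w$. This gives linear independence. ∎

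**(4.3) Proof of Theorem 3.2.1.** The assertion about measures was proved in (4.2). For an injective homomorphism $\ell:\Lambda\to\mathbb R$, let $\mathbb C_\ell$ be the field of series $\sum r_\lambda e^\lambda$ having finitely many terms in each region $\ell\le\mathrm{const}$. It contains $\mathbb C(\Lambda)$. Via Mellin transforms, we regard $\mathbb C_\ell\cdot\mathcal F_0$ as a space of functions on $\Xi$. It contains a copy of $\mathcal F^{\rm rat}$.

Suppose that $\ell(\alpha_s^\vee)>0$. Then (4.1.1) is the expansion of $b_s$ in $\mathbb C_{s\ell}$. For $\theta\in\mathbb C_\ell$ and $f\in\mathcal F_0$ we have
$$\tau_s(\theta f)={}^s\theta\cdot(T_s-b_s)f\ \in\ \mathbb C_{s\ell}\cdot\mathcal F_0,\tag{4.3.1}$$
with an absolutely convergent integral. For non-negative $f$ and $\theta$ with non-negative coefficients, this follows by monotone convergence, since each value of the right side is a finite sum. The general case follows by linearity.

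It suffices to treat $x=\dot w$ with $w=s_1\cdots s_n\in\widehat W$. The half-apartments
$$\gamma_{s_n},\quad s_n\gamma_{s_{n-1}},\quad\dots,\quad s_n\cdots s_2\gamma_{s_1}$$
all contain $C$ but not $w^{-1}C$. So their directions lie in an open half-space. By (2.2), we can choose $\ell$ positive on $\alpha_{s_n}^\vee,\ s_n\alpha_{s_{n-1}}^\vee,\ \dots,\ s_n\cdots s_2\alpha_{s_1}^\vee$.

Now (4.3.1) applies $n$ times in succession. By Tonelli's theorem, applied to $|f|$, the integral $\tau_{\dot w}f$ converges absolutely. It is the expansion over $\mathbb C_{w\ell}$ of $\tau_{s_1}^{\rm rat}\cdots\tau_{s_n}^{\rm rat}f$. This composite operator is a $\mathbb C(\Lambda)$-combination of products of the $T_s$. A common denominator of the coefficients is the required $\theta$. ∎

Thus our regularization is the summation of a series to a rational function, as in [Kap1], and
$$\tau_{\dot w}^{\rm rat}=\tau_{s_1}^{\rm rat}\cdots\tau_{s_n}^{\rm rat}e^{\dot\omega}.\tag{4.3.2}$$
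The argument applies to any reduced expression. From now on we omit the superscript "rat" on operators.

**(4.4) The relations.** The third relation of (2.3.2) follows from (4.1.3), from $\tau_rX_r^{-n}=X_r^n\tau_r$, and from $e^\omega b_s(e^\omega)^{-1}=b_r$.

*The quadratic relation.* For any operator $\tau$ satisfying $\tau\theta={}^s\theta\,\tau$, formula (2.3.1) gives
$$(\tau+b_s-q_s)(\tau+b_s+1)=\tau^2-c_s\,{}^sc_s.\tag{4.4.1}$$
The operator $T_s$ acts on the functions on $\widetilde P_s/\Delta$. Let $f_0$ be the characteristic function of $\mathcal K\Delta/\Delta$. By (2.1.1d), formula (4.1.5) applies with $n=0$ to $\theta f_0$ at every $g\in\mathcal K$. It gives
$$T_s(\theta f_0)=\bigl(q_s\,{}^s\theta+b_s(\theta-{}^s\theta)\bigr)f_0=(c_s\,{}^s\theta+b_s\theta)f_0.$$
By (4.4.1), the operator $(T_s-q_s)(T_s+1)$ kills $\mathbb C[\Lambda]f_0$. By (4.2.2), it has the form $\theta_1T_s+\theta_0$. But $1$ and $T_s$ act on $\mathbb C[\Lambda]f_0$ linearly independently over $\mathbb C[\Lambda]$, because $c_s\neq0$ and $s$ acts non-trivially. So the quadratic relation holds.

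Using (4.4.1) again, we get $\tau_s^2=c_s\,{}^sc_s$ on $\mathcal F_0$, and hence on $\mathcal F^{\rm rat}$. Thus
$$\sigma_s=c_s^{-1}\tau_s\quad\text{satisfies}\quad\sigma_s^2=1,\qquad T_s=q_s+c_s(\sigma_s-1).\tag{4.4.2}$$

*The braid relations.* Let $s\neq r$, and let $sr$ have finite order $m$. The element $(\dot s\dot r)^m\in\Lambda$ is inverted by both $\dot s$ and $\dot r$. So it lies in $\mathbb Q\alpha_s^\vee\cap\mathbb Q\alpha_r^\vee=0$. Hence $\dot s\dot r\cdots=\dot r\dot s\cdots$, with $m$ factors on each side. By (4.3.2) and the uniqueness of invariant measures,
$$\tau_s\tau_r\cdots=\kappa\,\tau_r\tau_s\cdots\qquad\text{for some }\kappa>0.\tag{4.4.3}$$
Comparing the semilinearity of the two sides, we see that $\theta\mapsto{}^s\theta$ and $\theta\mapsto{}^r\theta$ define an action of $W_{\{s,r\}}$ on $\mathbb C(\Lambda)$.

Let $y\in W_{\{s,r\}}$ and $s',r'\in\{s,r\}$ satisfy $y\gamma_{s'}=\gamma_{r'}$. By (2.2.1), ${}^yX_{s'}$ is a positive multiple of $X_{r'}$. It is inverted by $r'$, so it equals $X_{r'}$. Consequently ${}^yc_{s'}=c_{r'}$. For general $y$, the function ${}^yc_{s'}$ therefore depends only on the half-apartment $y\gamma_{s'}$.

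Substitute $\tau=c\,\sigma$ in (4.4.3) and move all rational functions to the left. On each side we obtain one factor for each half-apartment separating $C$ from its image under the longest element of $W_{\{s,r\}}$. These factors cancel, leaving $(\sigma_s\sigma_r)^m=\kappa$. Conjugation by $\sigma_s$ inverts the left side, so $\kappa^2=1$. Since $\kappa>0$, we get $\kappa=1$.

The crossed product $\mathbb C(\Lambda)\rtimes W_{\{s,r\}}$ thus acts on $\mathcal F^{\rm rat}$. As $\alpha_s^\vee,\alpha_r^\vee$ are linearly independent, we can rescale the $e^\lambda$ by a positive character so that $X_s,X_r$ become the coroot monomials. The action of $W_{\{s,r\}}$ then becomes the standard one.

We now use the following known fact ([Lu, §§3, 5]; see also [Mac, §4.3]). Take a based root datum with finite Weyl group, with parameters $(q_s,q'_s)$ that agree for conjugate simple reflections and satisfy $q_s=q'_s$ unless $\alpha_s(\Lambda)=2\mathbb Z$. Then the Demazure–Lusztig elements $q_s+c_s(s-1)$ of the crossed product satisfy the braid relations. The hypotheses hold by (2.1.1c) and (2.2). By (4.4.2), $T_s$ and $T_r$ satisfy the braid relation.

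**(4.5) Proof of Theorems 3.2.2 and 3.2.3.** By (4.4), $\mathcal H$ acts on $\mathcal F_0$. It preserves the functions with values in $\mathbb Z[1/p]$, so it acts on every $\mathcal F_{0,\zeta}$ with $p\in R^*$. The $T_w$ span $\mathcal H$, and their images form a basis of the endomorphism algebra by (4.2.2). This proves Theorem 3.2.3.

Expanding (4.3.2) gives
$$\tau_{\dot w}\in T_w+\sum_{y<w}\mathbb C(\Lambda)T_y.$$
So $H_{\rm rat}=\bigoplus_w\mathbb C(\Lambda)T_w$, and the relations show that this is an algebra. It contains $\mathcal H\otimes\mathbb C=\bigoplus_w\mathbb C[\Lambda]T_w$, which preserves $\mathcal F_0$.

Conversely, suppose that $\phi=\sum_{y\in Y}\theta_yT_y$ preserves $\mathcal F_0$. Let $w$ be maximal in $Y$. Take $f\in\mathcal F_0$ whose restriction to $\Xi_Y$ is supported on $\Sigma_{\dot w}$ and has integral 1. By (4.2.1), $\widehat{\phi f}(1)=\theta_w$. So $\theta_w$ is a Laurent polynomial. Subtract $\theta_wT_w$ and use induction on $Y$. This proves Theorem 3.2.2. ∎

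**(4.5.1) Remark.** The hypothesis on $R$ cannot be dropped. If $pR=0$, the subdivision argument of (4.2) shows that every invariant functional on $C_c^\infty(\Sigma_x,R)$ vanishes when $x$ has positive length. The proof of (4.2.2) then shows that the endomorphism algebra is spanned by the $e^\omega$ alone.

## Appendix. Facts on topological groups.

**(A.1) Polish groups.** Let $P$ be a Polish group, that is, a separable, completely metrizable topological group.

(a) If $P$ acts continuously and transitively on a Polish space, the orbit maps are open [Ef]. In particular, continuous surjective homomorphisms of Polish groups are open, and homomorphisms of Polish groups with closed graph are continuous.

(b) A subgroup of countable index which is analytic (a continuous image of a Polish space) is open. Indeed, it is non-meager and has the Baire property, so Pettis's theorem applies [Ke].

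(c) Every homomorphism from $P$ to a discrete lattice is continuous [Du].

(d) If $Q\subset P$ is a closed subgroup, then $P\to P/Q$ has a continuous section over every compact totally disconnected subset. This follows from Michael's zero-dimensional selection theorem [Mi].

**(A.2) Locally elliptic groups.** A locally compact group is *locally elliptic* if each compact subset lies in a compact open subgroup. This property passes to closed subgroups, quotients and extensions [CH, §4.D].

**(A.2.1) Lemma.** *Let $L$ be an $\mathcal O$-lattice and $H\subset SL(L)$ a closed subgroup. Suppose that all eigenvalues of all elements of $H$ on $L/\mathfrak mL$ have absolute value 1. Then each compact subset of $H$ lies in a compact subgroup.*

*Proof:* Over a finite extension of $k$, choose an $H$-stable flag in $L/\mathfrak mL$ with absolutely irreducible quotients. On each quotient the traces of $H$ are bounded. By Burnside's theorem and the non-degeneracy of the trace form, $H$ acts on it through a bounded group.

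So the image of $H$ modulo $\mathfrak m$ lies in an extension of a compact group by a unipotent group. The kernel of $SL(L/\mathfrak m^nL)\to SL(L/\mathfrak mL)$ is an iterated extension of additive groups of $k$-spaces. Hence the closure of the image of $H$ in each $SL(L/\mathfrak m^nL)$ is locally elliptic. A compact subset of $H$ therefore generates a group which is relatively compact at each level, and so in $SL(L)$. ∎

**(A.3) Trees.**

**(A.3.1) Theorem** [CCMT]. *Let $M$ be a non-amenable, totally disconnected, locally compact group. Suppose that it has a closed cocompact subgroup $U\rtimes\mathbb Z$, where a generator of $\mathbb Z$ contracts the non-compact group $U$. Then $M$ acts continuously and properly on a locally finite tree with all valencies at least 3, and the action on the ends is doubly transitive.*

Indeed, $U\rtimes\mathbb Z$ is amenable and hyperbolic by [CCMT, Theorem A], so $M$ is hyperbolic. By [CCMT, Theorem D], a non-amenable hyperbolic group with a closed cocompact amenable subgroup is, modulo a compact normal subgroup, either a rank one Lie group or a group acting on a tree in this way. The first case is excluded here. We erase any vertices of valency less than 3, and so allow inversions.
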